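\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}[thm]{Theorem A}
\newtheorem{thmB}[thm]{Theorem B}
\newtheorem{thmC}[thm]{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[thm]{}

\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BB}{\mathrm B}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Aoo}{\mathsf A_\infty}
\newcommand{\Coo}{\mathsf C_\infty}
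\newcommand{\as}{\text{\textexclamdown}}
\newcommand{\subsec}[1]{\begin{center}\textbf{#1}\end{center}\nopagebreak}

\title{Reconstructing derived schemes without the tensor product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the reconstruction theorems of Gabriel--Rosenberg and of Bondal--Orlov to derived algebraic geometry in characteristic zero. A quasi-compact quasi-separated derived scheme is determined by its stable $\infty$-category of quasi-coherent sheaves together with the t-structure. A projective Gorenstein derived scheme with ample or anti-ample canonical bundle is determined by its perfect complexes alone. Neither statement uses the tensor product of sheaves. Unlike its classical counterpart, the first theorem fails in every positive characteristic, even for locally isomorphic derived thickenings of a smooth projective variety. The positive results rest on a sheaf version of the theorem of Campos, Petersen, Robert-Nicoud and Wierstra on associative and commutative quasi-isomorphism.
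\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\begin{para}
How much of a space is remembered by its category of sheaves? For schemes, all of it. Gabriel \cite{Ga} recovered a noetherian scheme from its abelian category of quasi-coherent sheaves, and Rosenberg and Gabber extended this to quasi-separated schemes \cite{Br}. Bondal and Orlov \cite{BO} showed that the derived category is enough for a smooth projective variety with ample or anti-ample canonical bundle. These theorems justify the basic convention of noncommutative geometry, in which a linear category with no tensor product is regarded as a space.
\end{para}

\begin{para}
For derived schemes the classical proofs break down at their last step. A category supplies its rings of functions as \emph{endomorphism} rings, and these are only associative. Commutativity of an ordinary ring is a property, so classically nothing is lost. In derived geometry commutativity is extra structure, and it has to be matched coherently over all open subsets. Our first theorem says that in characteristic zero this can be done.

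For a closed subset $Z$ of a derived scheme $X$, let $\QCoh_Z(X)$ consist of the sheaves that vanish outside $Z$. We call an equivalence $\Phi\colon\QCoh(X)\to\QCoh(Y)$ \emph{local} if there is a homeomorphism $f\colon|X|\to|Y|$ such that
\[
\Phi(\QCoh_Z(X))=\QCoh_{f(Z)}(Y)
\]
for every closed $Z$ with quasi-compact complement.
\end{para}

\begin{thmA}
Let $X$ and $Y$ be quasi-compact quasi-separated derived schemes over a field $\K$ of characteristic zero. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ and $Y$ are isomorphic as derived schemes over $\K$.
\item There is a t-exact $\K$-linear equivalence $\QCoh(X)\simeq\QCoh(Y)$.
\item There is a local $\K$-linear equivalence $\QCoh(X)\simeq\QCoh(Y)$.
\end{enumerate}
\end{thmA}

\begin{para}
For $\K=\mathbf Q$ linearity is automatic. Moreover $\QCoh(X)$ and its t-structure are obtained from the connective part by stabilization. This gives a statement with no auxiliary structure in it.
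\end{para}

\begin{cor}
A quasi-compact quasi-separated derived $\mathbf Q$-scheme is determined, among such, by the bare $\infty$-category of its connective quasi-coherent sheaves.
\end{cor}

\begin{para}\label{gorenstein}
The second theorem dispenses with the t-structure. On a quasi-compact quasi-separated derived scheme $X$, let $\omega_X\in\QCoh(X)$ represent the functor $M\mapsto\Gamma(X,M)^\vee$, where $\vee$ denotes the $\K$-linear dual. We call $X$ \emph{projective Gorenstein} if its classical truncation $X_\cl$ is projective over $\K$, the sheaf $\bigoplus_i\pi_i\OO_X$ is coherent, and $\omega_X\simeq K_X[d]$ for a line bundle $K_X$ and an integer $d$. A line bundle is \emph{ample} if its restriction to $X_\cl$ is.
\end{para}

\begin{thmB}
Let $\K$ have characteristic zero. Let $X$ be a projective Gorenstein derived scheme such that $K_X$ or $K_X^{-1}$ is ample, and let $Y$ be any derived scheme with $Y_\cl$ proper over $\K$. If $\Perf(X)$ and $\Perf(Y)$ are equivalent as $\K$-linear stable $\infty$-categories, then $X\simeq Y$.
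\end{thmB}

\begin{para}
The derived zero locus in $\mathbf P^n$ of forms of degrees $d_1,\dots,d_r$ has $\omega\simeq\OO(\sum d_i-n-1)[n-r]$, by Serre duality and the self-duality of the Koszul complex. Theorem B therefore has the following consequence, in which the intersection may be non-reduced and of any excess dimension.
\end{para}

\begin{cor}
In characteristic zero, a derived intersection of hypersurfaces in $\mathbf P^n$ whose degrees do not add up to $n+1$ is determined by its perfect complexes, among derived schemes with proper classical truncation.
\end{cor}

\begin{para}
The Gabriel--Rosenberg theorem holds in every characteristic. Theorem A does not, and the failure can be purely global.
\end{para}

\begin{thmC}
Let $\K$ be an algebraically closed field of characteristic $p>0$. There are derived schemes $X$ and $Y$ over $\K$, with the same smooth projective classical truncation, such that:
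\begin{enumerate}[(i)]
\item $X$ and $Y$ are isomorphic over each affine open subset;
\item there is a t-exact $\K$-linear equivalence $\QCoh(X)\simeq\QCoh(Y)$;
\item $X$ and $Y$ are not isomorphic over $\K$.
\end{enumerate}
\end{thmC}

\begin{para}
Our starting point is the theorem of Campos, Petersen, Robert-Nicoud and Wierstra \cite[Theorem A]{CPRW}, which generalizes work of Saleh on formality \cite{Sa}. It says that in characteristic zero the associative quasi-isomorphism type of a commutative dg algebra determines its commutative quasi-isomorphism type. The commutative quasi-isomorphism is not obtained functorially, so applying the theorem on each affine open gives isomorphisms with no gluing data. The faithfulness theorem of the sequel \cite{CPRW2} does not supply such data either, and Theorem C shows that gluing can be a real obstruction. We therefore run the argument of \cite{CPRW} on all open sets at once.
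\end{para}

\begin{thm}\label{diagrams}
Let $I$ be a small category and $\K$ a field of characteristic zero. Let $A$ and $B$ be functors from $I$ to the $\infty$-category of commutative $\K$-algebras. If $A$ and $B$ are equivalent as functors to associative $\K$-algebras, then they are equivalent.
\end{thm}

\begin{para}
Several other results are close to ours. If the tensor product is retained, reconstruction is a case of Tannaka duality, and holds in all characteristics \cite[Chapter 9]{SAG}, \cite{BHL}. Gabriel's theorem has been extended to twisted sheaves by Antieau \cite{An} and to algebraic spaces by Calabrese--Groechenig \cite{CG}. The Bondal--Orlov theorem has been extended to Gorenstein varieties by Ballard \cite{Ba}. These extensions all concern underived spaces. We take from \cite{BO} the idea of viewing pluricanonical sections as natural transformations into powers of the Serre functor. Lemma \ref{rankone} is a dg form of a fact about tilting complexes over commutative rings due to Yekutieli \cite{Ye} and Rouquier--Zimmermann \cite{RZ}. Flynn-Connolly \cite{FC} showed that the theorem of \cite{CPRW} fails for strictly commutative dg algebras in characteristic two. Theorem C has a different origin, namely the counterexamples of Antieau--Bhatt--Mathew \cite{ABM} to the Hochschild--Kostant--Rosenberg decomposition.
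\end{para}

\begin{para}
The limits of this paper should be stated plainly. It extends \cite{CPRW} and does not supersede it: the deformation theory in Section 1 is theirs. Our contribution is the passage to sheaves, the two reconstruction theorems, and the counterexample. We make no progress on the main question left open there, the isomorphism problem for enveloping algebras of non-nilpotent Lie algebras. Also, Theorems A and B assert only that an isomorphism $X\simeq Y$ exists, and not that it induces the given equivalence of categories.
\end{para}

\subsec{Outline of the proofs}

\begin{para}
Section 1 recalls the gauge criterion of \cite{CPRW}, for an arbitrary target operad. In Section 2 we apply it to the operad of natural operations on a minimal injective resolution of a diagram, and obtain Theorem \ref{diagrams}. Section 3 shows that a local equivalence sends $\OO_X$ to an invertible sheaf. It therefore identifies the two structure sheaves as sheaves of associative algebras, and Theorem A follows. In Section 4 we prove Theorem B by showing that the given equivalence is local. Section 5, which is independent of the others, proves Theorem C.
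\end{para}

\subsec{Conventions}

\begin{para}\label{facts}
Until Section 5 the field $\K$ has characteristic zero. Gradings are homological, and operadic notation is that of \cite{LV}. A derived scheme is a spectral scheme over $\K$ in the sense of \cite{SAG}, so its structure sheaf is connective. All functors between categories of sheaves are derived, and $\Map$ denotes the $\K$-linear mapping complex. We use the following standard facts about a quasi-compact quasi-separated derived scheme $X$ \cite[\S\S2.2.6, 2.5.4, 9.6.1]{SAG}.
\begin{enumerate}
\item $\QCoh(X)$ has a t-structure whose heart is the abelian category of quasi-coherent sheaves on $X_\cl$. An object vanishes on an open set if and only if all its homotopy sheaves do.
\item For a quasi-compact open $j\colon U\to X$, the functor $j_*$ is fully faithful. Thus $\QCoh(U)$ is the quotient of $\QCoh(X)$ by $\QCoh_{X\setminus U}(X)$.
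\item The compact objects of $\QCoh(X)$ are the perfect complexes, and $\QCoh(X)=\mathrm{Ind}\,\Perf(X)$.
\end{enumerate}
By (3) the functor $\Gamma(X,-)$ preserves colimits, so the object $\omega_X$ of \S\ref{gorenstein} exists.
\end{para}

\section{Deformation theory with values in an operad}

\begin{para}
Let $\mathsf E$ be a dg operad. Consider the convolution dg Lie algebras \cite[\S6.4]{LV}
\[
\h(\mathsf E)=\prod_{n\ge2}\Hom_{\mathbb S_n}(\mathsf{Com}^\as(n),\mathsf E(n)),\qquad
\g(\mathsf E)=\prod_{n\ge2}\Hom_{\mathbb S_n}(\mathsf{Ass}^\as(n),\mathsf E(n)).
\]
Both are complete for the filtration in which $F^q$ is the product over $n\ge q+1$. Up to operadic suspension, the surjection $\mathsf{Ass}^\as\to\mathsf{Com}^\as$ is dual to $\mathsf{Lie}\to\mathsf{Ass}$. It makes $\h(\mathsf E)$ a dg Lie subalgebra of $\g(\mathsf E)$.
\end{para}

\begin{para}\label{inputs}
We quote two results.
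\begin{enumerate}[(a)]
\item \cite[Theorem 1.7]{CPRW} Let $\h\subseteq\g=F^1\g$ be complete filtered dg Lie algebras. Suppose that there is a filtration-preserving chain map $\g\to\h$ which is $\h$-linear and restricts to the identity of $\h$. Then Maurer--Cartan elements of $\h$ that are gauge equivalent in $\g$ are gauge equivalent in $\h$.
\item \cite{Gr}, \cite[Section 2]{CPRW} The map $\mathsf{Lie}\to\mathsf{Ass}$ has a left inverse as a map of infinitesimal $\mathsf{Lie}$-bimodules.
\end{enumerate}
In \cite[Section 3]{CPRW} these are combined for the endomorphism operad of a chain complex. The same argument works for any operad.
\end{para}

\begin{prop}\label{gauge}
Two Maurer--Cartan elements of $\h(\mathsf E)$ that are gauge equivalent in $\g(\mathsf E)$ are gauge equivalent in $\h(\mathsf E)$.
\end{prop}

\begin{proof}
Dualizing \S\ref{inputs}(b) gives a section $\sigma\colon\mathsf{Com}^\as\to\mathsf{Ass}^\as$ which is a map of infinitesimal $\mathsf{Com}^\as$-bicomodules. Precomposition with $\sigma$ is a filtered chain retraction $\g(\mathsf E)\to\h(\mathsf E)$. Let $\xi\in\g(\mathsf E)$ and $\zeta\in\h(\mathsf E)$. The two terms of $[\xi,\zeta]$ are obtained by applying the left or right infinitesimal coaction of $\mathsf{Com}^\as$ on $\mathsf{Ass}^\as$, then applying $\xi$ and $\zeta$ to the two factors, and then composing in $\mathsf E$. Since $\sigma$ commutes with both coactions, $[\xi,\zeta]\sigma=[\xi\sigma,\zeta]$. Now apply \S\ref{inputs}(a).
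\end{proof}

\section{A consequence for diagrams of algebras}

\begin{para}
This section proves Theorem \ref{diagrams}. A \emph{diagram} is a functor from $I$ to chain complexes, or equivalently a complex in the Grothendieck category of functors from $I$ to vector spaces. Tensor products are formed objectwise, so they preserve quasi-isomorphisms. We write $\Hom_I$ for the complex of natural transformations. All algebra structures and $\infty$-morphisms on diagrams are required to be strictly natural in $I$. We denote $\infty$-morphisms by $\rightsquigarrow$.
\end{para}

\begin{para}\label{minimal}
A diagram need not be quasi-isomorphic to its homology, so we need a substitute for minimal models. Recall that $V$ is \emph{K-injective} if $\Hom_I(-,V)$ preserves quasi-isomorphisms. Every diagram has a quasi-isomorphism to a K-injective complex of injectives \cite[Tag 079P]{St}. Every complex of injectives is the direct sum of a contractible complex and a \emph{minimal} one, meaning one whose homotopy self-equivalences are all isomorphisms \cite[Appendix B]{Kr}. Hence every diagram has a quasi-isomorphism to a minimal K-injective diagram. A quasi-isomorphism between two minimal K-injective diagrams is a homotopy equivalence, and therefore an isomorphism.
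\end{para}

\begin{lem}\label{transfer}
Let $A$ be a diagram of $\Coo$-algebras, and let $f\colon A\to V$ be a quasi-isomorphism to a K-injective diagram. Then $V$ has a $\Coo$-structure for which $f$ is the linear term of a $\Coo$-morphism $A\rightsquigarrow V$.
\end{lem}

\begin{proof}
Put $\BB_nV=\mathsf{Com}^\as(n)\otimes_{\mathbb S_n}V^{\otimes n}$ and $\BB V=\bigoplus_{n\ge1}\BB_nV$. Let $D_A$ be the bar differential on $\BB A$. We construct a coderivation $D$ of $\BB V$ and a coalgebra map $F\colon\BB A\to\BB V$, one component at a time. Their linear terms are the differential of $V$ and the map $f$.

Suppose that the components of arity less than $n$ have been chosen so that $D^2$ and $R=DF-FD_A$ vanish in weights less than $n$. As $D^2$ is a coderivation and $R$ is a coderivation along $F$, their restrictions to weight $n$ take values in $V$. Call these restrictions
\[
o\in\Hom_I(\BB_nV,V)\qquad\text{and}\qquad o'\in\Hom_I(\BB_nA,V).
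\]
The map $f^*\colon\Hom_I(\BB_nV,V)\to\Hom_I(\BB_nA,V)$ is a quasi-isomorphism, because $V$ is K-injective and $\BB_n$ preserves quasi-isomorphisms in characteristic zero. The identities $[D,D^2]=0$ and $DR+RD_A=D^2F$ give
\[
\partial o=0\qquad\text{and}\qquad\partial o'=f^*o.
\]
Hence $o=-\partial m$ for some $m$. Then $o'+f^*m$ is a cycle, so it equals $-f^*z-\partial f_n$ for some cycle $z$ and some $f_n$. Take $m+z$ and $f_n$ as the components of arity $n$ of $D$ and $F$. This replaces $o$ by $o+\partial(m+z)=0$, and $o'$ by $o'+f^*(m+z)+\partial f_n=0$.
\end{proof}

\begin{lem}\label{extend}
Let $g\colon A\rightsquigarrow A'$ and $h\colon A\rightsquigarrow W$ be $\Aoo$-quasi-isomorphisms of diagrams, with $W$ K-injective. Then there is an $\Aoo$-quasi-isomorphism $A'\rightsquigarrow W$.
\end{lem}

\begin{proof}
Here let $\BB$ denote the associative bar construction. The complex $\Hom_I(\BB A,W)$ is an $\Aoo$-algebra under convolution, and hence an $\mathsf L_\infty$-algebra. It is complete for the weight filtration, and its Maurer--Cartan elements are the $\Aoo$-morphisms $A\rightsquigarrow W$. Precomposition with $g$ is a strict filtered morphism
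\[
\Hom_I(\BB A',W)\longrightarrow\Hom_I(\BB A,W).
\]
Since $W$ is K-injective, this is a quasi-isomorphism on associated graded complexes. By completeness it is one on every step of the filtration. Such a morphism induces a bijection on homotopy classes of Maurer--Cartan elements \cite[Theorem 1.1]{DR}. So there is $h'\colon A'\rightsquigarrow W$ with $h'g$ homotopic to $h$. Reducing modulo $F^2$, we find that the chain maps $h'_1g_1$ and $h_1$ are homotopic. Therefore $h'_1$ is a quasi-isomorphism.
\end{proof}

\begin{prop}\label{strict}
Let $A$ and $B$ be diagrams of non-unital commutative dg algebras. If they are joined by a zig-zag of quasi-isomorphisms of diagrams of associative dg algebras, then they are joined by such a zig-zag of diagrams of non-unital commutative dg algebras.
\end{prop}

\begin{proof}
By \S\ref{minimal} and Lemma \ref{transfer}, there are $\Coo$-quasi-isomorphisms $A\rightsquigarrow V$ and $B\rightsquigarrow W$ with $V$ and $W$ minimal K-injective. In particular, $B$ and $V$ are joined by a zig-zag of $\Aoo$-quasi-isomorphisms. Move the morphism $B\rightsquigarrow W$ along this zig-zag, using composition or Lemma \ref{extend} according to the direction of each arrow. The outcome is an $\Aoo$-quasi-isomorphism $V\rightsquigarrow W$.

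By \S\ref{minimal} its linear term is an isomorphism, which we use to identify $W$ with $V$. We now have two $\Coo$-structures on $V$ and an $\Aoo$-isotopy between them, that is, an $\Aoo$-morphism whose linear term is the identity.

Let $\mathsf E$ be the dg operad with $\mathsf E(n)=\Hom_I(V^{\otimes n},V)$. Then $\g(\mathsf E)$ is the dg Lie algebra of natural coderivations of $\mathsf{Ass}^\as(V)$ that strictly lower the weight. Its Maurer--Cartan elements are the $\Aoo$-structures on $V$. Such coderivations are locally nilpotent, so $\exp$ and $\log$ identify those of degree zero with the natural coalgebra automorphisms whose linear term is the identity. Under this identification the gauge action is conjugation of the bar differential. Thus gauge equivalence in $\g(\mathsf E)$ is $\Aoo$-isotopy. In the same way, gauge equivalence in $\h(\mathsf E)$ is $\Coo$-isotopy.

Proposition \ref{gauge} now gives a $\Coo$-isotopy $V\rightsquigarrow W$. The commutative bar-cobar construction produces a zig-zag of diagrams of commutative dg algebras
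\[
A\longleftarrow\Omega\BB A\longrightarrow\Omega\BB V\cong\Omega\BB W\longleftarrow\Omega\BB B\longrightarrow B.
\]
Each arrow is a quasi-isomorphism at every object of $I$, by \cite[\S\S11.3--11.4]{LV}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diagrams}]
Commutative and associative $\K$-algebras are modelled by unital commutative and associative dg algebras, and functors into these $\infty$-categories are modelled by strict diagrams \cite[Propositions 7.1.4.6, 7.1.4.11, 1.3.4.25]{HA}. So we may take $A$ and $B$ to be strict diagrams, joined by a zig-zag of associative quasi-isomorphisms.

By Proposition \ref{strict} they are equivalent as non-unital commutative algebras in the symmetric monoidal $\infty$-category $\mathrm{Fun}(I,\mathrm{Mod}_\K)$. In any symmetric monoidal $\infty$-category, unital commutative algebras that are equivalent as non-unital algebras are equivalent \cite[Corollary 5.4.4.7]{HA}. This way of treating units is the one used in \cite[Section 3]{CPRW}.
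\end{proof}

\section{Proof of Theorem A}

\begin{para}
Clearly (i) implies (ii). We show that (ii) implies (iii), and then that (iii) implies (i).
\end{para}

\begin{prop}
A t-exact equivalence $\Phi\colon\QCoh(X)\to\QCoh(Y)$ is local.
\end{prop}

\begin{proof}
The functor $\Phi$ restricts to an equivalence of hearts. The Gabriel--Rosenberg theorem, in the form proved in \cite{Br}, says that every equivalence between the abelian categories of quasi-coherent sheaves on two quasi-separated schemes is the composite of an isomorphism of schemes and a twist by a line bundle. Let $f\colon X_\cl\to Y_\cl$ be this isomorphism. An object of the heart vanishes outside $Z$ if and only if its image vanishes outside $f(Z)$. Since $\Phi$ commutes with taking homotopy sheaves, \S\ref{facts}(1) extends this to all objects.
\end{proof}

\begin{lem}\label{rankone}
Let $B$ be a connective commutative $\K$-algebra with $\pi_0B$ local, and let $L$ be a perfect $B$-module. Suppose that $\End_B(L)$ is connective and that $\pi_0\End_B(L)$ is commutative and nonzero. Then $L\simeq B[e]$ for some integer $e$.
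\end{lem}

\begin{proof}
Let $\kappa$ be the residue field. The lowest nonzero homotopy group of a nonzero perfect module is finitely generated over $\pi_0B$. By Nakayama's lemma, tensoring with $\kappa$ therefore does not change the lowest degree in which a perfect module has homotopy. Let $e$ be this degree for $L$.

The complex $\End_\kappa(L\otimes_B\kappa)\simeq\End_B(L)\otimes_B\kappa$ is connective. Hence $L\otimes_B\kappa$ is concentrated in a single degree, necessarily $e$. Lift a basis to a map $B^n[e]\to L$. Its cone is perfect and vanishes after tensoring with $\kappa$, so it is zero. Thus $\pi_0\End_B(L)$ is the ring of $n\times n$ matrices over $\pi_0B$, and $n=1$.
\end{proof}

\begin{prop}\label{localiso}
If there is a local $\K$-linear equivalence $\Phi\colon\QCoh(X)\to\QCoh(Y)$, then $X\simeq Y$.
\end{prop}

\begin{proof}
Identify $|X|$ with $|Y|$ by the given homeomorphism. Let $I$ be the opposite of the poset of quasi-compact open subsets. By \S\ref{facts}(2) and the universal property of quotients, $\Phi$ induces $\K$-linear equivalences
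\[
\QCoh(U,\OO_X|_U)\simeq\QCoh(U,\OO_Y|_U),
\]
naturally in $U\in I$. Put $L=\Phi(\OO_X)$. This object is compact, hence perfect. Taking endomorphisms gives an equivalence of $I$-diagrams of associative $\K$-algebras
\begin{equation}\label{ends}
\OO_X(U)\simeq\End(L|_U).
\end{equation}

Pass to the colimit over the neighbourhoods of a point $x$. Since $L$ is perfect, we obtain $\OO_{X,x}\simeq\End_{\OO_{Y,x}}(L_x)$. By Lemma \ref{rankone}, $L_x$ is a shift of $\OO_{Y,x}$. So the evaluation map $L^\vee\otimes L\to\OO_Y$ is an equivalence on all stalks, and $L$ is invertible.

Replace $\Phi$ by $\Phi(-)\otimes L^{-1}$, which is local for the same homeomorphism. Then \eqref{ends} says that $U\mapsto\OO_X(U)$ and $U\mapsto\OO_Y(U)$ are equivalent as $I$-diagrams of associative algebras. By Theorem \ref{diagrams} they are equivalent as diagrams of commutative algebras. The quasi-compact opens form a basis closed under finite intersections, so every sheaf is the right Kan extension of its restriction to $I$ \cite[Proposition 1.1.4.4]{SAG}. Hence $\OO_X\simeq\OO_Y$ as sheaves of commutative $\K$-algebras. This proves the proposition and Theorem A.
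\end{proof}

\section{Proof of Theorem B}

\begin{para}
We will show that an equivalence as in Theorem B is local. For this we describe supports in terms of natural transformations. Given an exact endofunctor $T$ and a natural transformation $\eta\colon\id\to T$, define
\[
\Tel_\eta(M)=\operatorname{colim}\bigl(M\xrightarrow{\eta_M}TM\xrightarrow{\eta_{TM}}T^2M\longrightarrow\cdots\bigr).
\]
The next lemma applies to any quasi-compact quasi-separated derived scheme $Y$. It does not assume that $\eta$ is compatible with tensor products.
\end{para}

\begin{lem}\label{telescope}
Let $P\in\QCoh(Y)$ be invertible, and let $\eta\colon\id\to(-)\otimes P$ be a natural transformation. Let $V=\operatorname{Spec}B$ be an affine open with a trivialization $P|_V\simeq\OO_V[e]$, and let $t\in\pi_{-e}B$ be the restriction of $\eta_{\OO_Y}$. Then for every $M$, the map $\eta_M$ acts on $\pi_i\Gamma(V,M)$ as multiplication by $t$, up to a sign that is $+1$ when $i=e=0$.

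In particular, if $P$ is a line bundle, then $\Tel_\eta(M)=0$ if and only if $M\in\QCoh_{Z(\eta)}(Y)$. Here $Z(\eta)$ is the zero locus of the section $\eta_{\OO_Y}$ on $Y_\cl$.
\end{lem}

\begin{proof}
Let $j\colon V\to Y$ be the inclusion. The unit $M\to j_*j^*M$ is an equivalence over $V$, so by naturality we may replace $M$ by $j_*j^*M$. For the same reason, $\eta_{j_*\OO_V}$ is given by $t$ over $V$. Every element of $\pi_i\Gamma(V,M)$ is the image of the generator under a map $j_*\OO_V[i]\to j_*j^*M$. The first assertion follows by naturality, since natural transformations of exact functors commute with shifts.

If $P$ is a line bundle, it follows that $\Tel_\eta(M)$ vanishes on $V$ exactly when $\pi_*\Gamma(V,M)[t^{-1}]=0$. This is the second assertion.
\end{proof}

\begin{para}\label{points}
Suppose that $Y_\cl$ is noetherian and that $y$ is a closed point. On an affine neighbourhood of $y$, form the Koszul complex on generators of the maximal ideal. Its pushforward $E_y$ is a nonzero perfect complex on $Y$ supported at $y$. Clearly $\Map(E_y,E_{y'})=0$ when $y\ne y'$.

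In contrast, two nonzero perfect complexes $E$ and $F$ supported at the \emph{same} closed point $y$ have $\Map(E,F)\ne0$. Indeed, $E^\vee\otimes F$ has nonzero fibre at $y$. It is supported at $y$, so its global sections agree with its sections over an affine neighbourhood, and these are nonzero.
\end{para}

\begin{prop}\label{polarized}
Let $X$ be a derived scheme with $X_\cl$ projective and $\bigoplus_i\pi_i\OO_X$ coherent, and let $N$ be an ample line bundle on $X$. Let $Y$ be a derived scheme with $Y_\cl$ proper, and let $N'\in\QCoh(Y)$ be invertible. If a $\K$-linear equivalence $\Phi\colon\QCoh(X)\to\QCoh(Y)$ satisfies
\[
\Phi(-\otimes N)\simeq\Phi(-)\otimes N',
\]
then $\Phi$ is local.
\end{prop}

\begin{proof}
Use $\Phi$ to identify the two categories. We then have one category and one autoequivalence $T$, which is $-\otimes N$ on $X$ and $-\otimes N'$ on $Y$. For $n\ge1$, a section $s\in\pi_0\Gamma(X,N^n)$ defines a natural transformation $\eta^s\colon\id\to T^n$. By Lemma \ref{telescope}, applied on $X$,
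\begin{equation}\label{torsion}
\Tel_{\eta^s}(M)=0\iff M\in\QCoh_{Z(s)}(X).
\end{equation}
The Postnikov filtration of $\OO_X$ is finite with coherent layers. So Serre vanishing shows that $\pi_0\Gamma(X,N^n)\to H^0(X_\cl,N^n)$ is surjective for $n\gg0$. Fix $n$ and sections $s_0,\dots,s_r\in\pi_0\Gamma(X,N^n)$ which embed $X_\cl$ in $\mathbf P^r$.

\medskip
\emph{Step 1: $N'$ is a line bundle.} By Lemma \ref{rankone}, $N'$ is locally of the form $\OO_Y[e]$, with $e$ locally constant. Suppose that $e\ne0$ near some closed point $y$. Mapping complexes between perfect complexes on $X$ have finite total homology. Hence $\pi_*\Gamma(Y,E_y)=\pi_*\Map(\OO_Y,E_y)$ is finite-dimensional.

By Lemma \ref{telescope}, each $\eta^{s_i}$ acts on this graded vector space by an operator of degree $-ne\ne0$. Such an operator is nilpotent, so $\Tel_{\eta^{s_i}}(E_y)=0$ for all $i$. The $s_i$ have no common zero, so \eqref{torsion} forces $E_y=0$. This is a contradiction.

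\medskip
\emph{Step 2: a map $g\colon|Y|\to|X|$.} For $s\in\pi_0\Gamma(X,N^m)$, let $t(s)\in H^0(Y_\cl,N'^m)$ be the section defined by $\eta^s_{\OO_Y}$. The assignment $s\mapsto t(s)$ is $\K$-linear. It is also multiplicative. Indeed, $\eta^{s's}_M=\eta^{s'}_{T^mM}\circ\eta^s_M$, and on local sections over $Y$ the first factor acts as multiplication by $t(s')$, by Lemma \ref{telescope}. That lemma and \eqref{torsion} also give
\begin{equation}\label{zeros}
\QCoh_{Z(s)}(X)=\QCoh_{Z(t(s))}(Y).
\end{equation}

A common zero of $t(s_0),\dots,t(s_r)$ would give a nonzero object $E_y$ lying in every $\QCoh_{Z(s_i)}(X)$. So there is none, and these sections define a proper morphism $g\colon Y_\cl\to\mathbf P^r$. Apply \eqref{zeros} to homogeneous polynomials of positive degree in the $s_i$, and take intersections. For every closed $W\subseteq\mathbf P^r$ we obtain
\begin{equation}\label{preimage}
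\QCoh_{|X|\cap W}(X)=\QCoh_{g^{-1}(W)}(Y).
\end{equation}
Taking $W=|X|$ shows that $g$ maps $|Y|$ into $|X|$.

\medskip
\emph{Step 3: $g$ is a homeomorphism.} Let $x\in X$ be a closed point. By \eqref{preimage}, the fibre $g^{-1}(x)$ is nonempty. Suppose that it contains two closed points $y\ne y'$. Then $E_y$ and $E_{y'}$ are nonzero compact objects of $\QCoh(X)$, supported at $x$, with $\Map(E_y,E_{y'})=0$. This contradicts \S\ref{points}. Hence $g\colon|Y|\to|X|$ is a closed continuous map which is bijective on closed points.

In a scheme of finite type over a field, a closed subset is determined by its closed points. Therefore $g$ is surjective, and $g^{-1}g(W)=W$ for every closed $W\subseteq|Y|$. So $g^{-1}$ is a bijection between the lattices of closed subsets. Both spaces are sober, so $g$ is a homeomorphism. By \eqref{preimage}, $\Phi$ is local.
\end{proof}

\begin{proof}[Proof of Theorem B]
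By \S\ref{facts}(3), the given equivalence extends to a $\K$-linear equivalence $\Phi\colon\QCoh(X)\to\QCoh(Y)$. On either derived scheme, for $F$ perfect and $E$ arbitrary, there are natural equivalences
\[
\Map(E,F\otimes\omega)\simeq\Map(F^\vee\otimes E,\omega)\simeq\Map(F,E)^\vee.
\]
By Yoneda's lemma, the functor $F\mapsto F\otimes\omega$ on compact objects depends only on the $\K$-linear category. Extending by colimits gives
\[
\Phi(-\otimes\omega_X)\simeq\Phi(-)\otimes\omega_Y.
\]
Since $\omega_X=K_X[d]$ is invertible, tensoring with $\omega_Y$ is an equivalence. Hence $\omega_Y$ is invertible.

Choose $\epsilon=\pm1$ so that $N=K_X^\epsilon$ is ample, and put $N'=(\omega_Y[-d])^\epsilon$. Proposition \ref{polarized} shows that $\Phi$ is local, and Proposition \ref{localiso} gives $X\simeq Y$.
\end{proof}

\section{Proof of Theorem C}

\begin{para}\label{abm}
Now let $\K$ be algebraically closed of characteristic $p>0$. Derived schemes are modelled on simplicial commutative $\K$-algebras. For a smooth variety $S$, put $\OO=\OO_S$ and let $\HH=\OO\otimes_{\OO\otimes_\K\OO}\OO$ be the Hochschild complex, viewed as an object of $\QCoh(S)$. Then $\pi_i\HH=\Omega^i_S$. The Postnikov filtration of $\HH$ gives the Hochschild--Kostant--Rosenberg spectral sequence, from $H^j(S,\Omega^i_S)$ to Hochschild homology.

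By \cite[Theorem 1.1]{ABM}, there is a smooth projective $S$ for which the differential
\[
d_p\colon H^0(S,\Omega^1_S)\longrightarrow H^p(S,\Omega^p_S)
\]
is nonzero. Fix such an $S$. Let $\mathcal L=(\tau_{\ge1}\HH)[-1]$ and $M=\tau_{\ge1}\mathcal L$. There is a fibre sequence
\[
M\longrightarrow\mathcal L\xrightarrow{\ q\ }\Omega^1_S\xrightarrow{\ \kappa\ }M[1].
\]
The class $\kappa$ is nonzero. Otherwise $q$ would have a section, and every element of $H^0(S,\Omega^1_S)$ would be a permanent cycle.
\end{para}

\begin{para}\label{derivations}
Let $P\in\QCoh(S)$ be connective, and let $\OO\oplus P$ be the trivial square-zero extension. Consider sections of the projection $\OO\oplus P\to\OO$. As maps of sheaves of simplicial commutative algebras, they are classified by maps $\Omega^1_S\to P$.

As maps of sheaves of associative algebras, they are classified by bimodule maps to $P$ from the fibre of the multiplication $\OO\otimes_\K\OO\to\OO$ \cite[Theorem 7.3.5.1]{HA}. The base change of this fibre to $\OO$ is the fibre of $\OO\to\HH$, which is $\mathcal L$. So the associative sections are classified by maps $\mathcal L\to P$.

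Forgetting commutativity is natural in $P$, so it is given by precomposition with a map $\mathcal L\to\Omega^1_S$. For $P$ in the heart, both kinds of section are ordinary derivations. This map is therefore an isomorphism on $\pi_0$, and we may identify it with $q$.
\end{para}

\begin{proof}[Proof of Theorem C]
Let $d_0,d_\kappa\colon\OO\to\OO\oplus M[1]$ be the sections classified by $0$ and $\kappa$. Define sheaves of simplicial commutative algebras on $|S|$ by the homotopy pullbacks
\[
\OO_X=\OO\times_{d_\kappa,\ \OO\oplus M[1],\ d_0}\OO,\qquad
\OO_Y=\OO\times_{d_0,\ \OO\oplus M[1],\ d_0}\OO\simeq\OO\oplus M.
\]
Both are extensions of $\OO$ by $M$. The homotopy sheaves of $M$ are coherent and lie in positive degrees. So these sheaves define derived schemes $X$ and $Y$ with classical truncation $S$.

(i) Over an affine open, $\Omega^1_S$ is projective and $\pi_0(M[1])=0$. So $\kappa$ vanishes there, and the two pullbacks are equivalent.

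(ii) We have $\kappa q\simeq0$. By \S\ref{derivations}, $d_\kappa$ and $d_0$ are homotopic as maps of sheaves of associative algebras over $\OO$. Hence $\OO_X\simeq\OO_Y$ as sheaves of associative $\K$-algebras. The category $\QCoh(X)$ is the limit, over affine opens $U$, of the categories of left $\OO_X(U)$-modules, and likewise for $Y$. This description, with its t-structure, uses only the associative structure.

(iii) The map $\OO_Y\to\pi_0\OO_Y$ has a section as a map of sheaves of simplicial commutative $\K$-algebras. If $X$ were isomorphic to $Y$ over $\K$, then $\OO_X\to\pi_0\OO_X=\OO$ would have one too. By the universal property of the pullback, such a section gives a homotopy between $d_\kappa$ and $d_0$ over $\OO$. This contradicts $\kappa\ne0$.
\end{proof}

\begin{thebibliography}{CPRW2}

\bibitem[ABM]{ABM} B.~Antieau, B.~Bhatt and A.~Mathew, \emph{Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$}, Forum Math. Sigma 9 (2021).

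\bibitem[An]{An} B.~Antieau, \emph{A reconstruction theorem for abelian categories of twisted sheaves}, J. Reine Angew. Math. 712 (2016).

\bibitem[Ba]{Ba} M.~Ballard, \emph{Derived categories of sheaves on singular schemes with an application to reconstruction}, Adv. Math. 227 (2011).

\bibitem[BHL]{BHL} B.~Bhatt and D.~Halpern-Leistner, \emph{Tannaka duality revisited}, Adv. Math. 316 (2017).

\bibitem[BO]{BO} A.~Bondal and D.~Orlov, \emph{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. 125 (2001).

\bibitem[Br]{Br} M.~Brandenburg, \emph{Rosenberg's reconstruction theorem (after Gabber)}, Expo. Math. 36 (2018); arXiv:1310.5978.

\bibitem[CG]{CG} J.~Calabrese and M.~Groechenig, \emph{Moduli problems in abelian categories and the reconstruction theorem}, Algebr. Geom. 2 (2015).

\bibitem[CPRW]{CPRW} R.~Campos, D.~Petersen, D.~Robert-Nicoud and F.~Wierstra, \emph{Lie, associative and commutative quasi-isomorphism}, Acta Math. 233 (2024); arXiv:1904.03585.

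\bibitem[CPRW2]{CPRW2} R.~Campos, D.~Petersen, D.~Robert-Nicoud and F.~Wierstra, \emph{Commutative homotopical algebra embeds into non-commutative homotopical algebra}, arXiv:2211.02387.

\bibitem[DR]{DR} V.~Dolgushev and C.~Rogers, \emph{A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras}, J. Algebra 430 (2015).

\bibitem[FC]{FC} O.~Flynn-Connolly, \emph{An obstruction theory for strictly commutative algebras in positive characteristic}, arXiv:2404.16681.

\bibitem[Ga]{Ga} P.~Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France 90 (1962).

\bibitem[Gr]{Gr} J.~Griffin, \emph{Operadic comodules and (co)homology theories}, preprint, 2014.

\bibitem[Kr]{Kr} H.~Krause, \emph{The stable derived category of a noetherian scheme}, Compos. Math. 141 (2005).

\bibitem[LV]{LV} J.-L.~Loday and B.~Vallette, \emph{Algebraic operads}, Grundlehren Math. Wiss. 346, Springer, 2012.

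\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[SAG]{SAG} J.~Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[RZ]{RZ} R.~Rouquier and A.~Zimmermann, \emph{Picard groups for derived module categories}, Proc. London Math. Soc. 87 (2003).

\bibitem[Sa]{Sa} B.~Saleh, \emph{Noncommutative formality implies commutative and Lie formality}, Algebr. Geom. Topol. 17 (2017).

\bibitem[St]{St} The Stacks Project authors, \emph{The Stacks Project}.

\bibitem[Ye]{Ye} A.~Yekutieli, \emph{Dualizing complexes, Morita equivalence and the derived Picard group of a ring}, J. London Math. Soc. 60 (1999).

\end{thebibliography}

\end{document}
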